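\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Aff}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\oC}{\overline C}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\vir}[1]{[#1]^{\mathrm{vir}}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\vd}{\mathrm{vd}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\Chow}{\operatorname{Chow}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\R}{\mathrm R}
\newcommand{\ctop}{c_{\mathrm{top}}}

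\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{Reduced invariants from singular curves in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the invariants defined by moduli spaces of maps from reduced smoothable curves with arbitrary singularities. In every genus and for every smooth projective target, we give a numerical condition on the contracted subcurves under which they equal the reduced invariants, defined here by counting finite maps. For threefolds we determine the invariants of every such space, and we relate reduced and Gromov--Witten invariants by a formula of Gopakumar--Vafa type. This extends a theorem of Battistella, Carocci and Manolache from genus one curves on the quintic to all genera and all threefolds.
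\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gromov--Witten invariants receive contributions from curves of lower genus with contracted components attached. One way to remove them is to forbid some contracted components and to allow worse singularities in exchange. L.~Battistella, F.~Carocci and C.~Manolache \cite{BCM} proved that this works in genus one for the quintic threefold: trading elliptic tails for cusps produces the Vakil--Zinger reduced invariants. They conjectured the same for all threefolds, and suggested that the Gopakumar--Vafa formula should admit a similar interpretation in higher genus. We study the effect of such an exchange in every genus and for every smooth projective target.

\subsection{Reduced invariants}
In this paper a \emph{curve} is reduced, connected and projective, and its markings are arbitrary points. Let $\fU_{g,k}$ be the stack of $k$-pointed curves of arithmetic genus $g$, and let $\fV_{g,k}$ be the closure of the smooth locus $\mathcal M_{g,k}$, see \cite{Sm2}. It is integral of dimension $3g-3+k$.

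Let $X$ be a smooth projective variety of dimension $n$, and $\beta\neq0$ a curve class. Set
\[e=c_1(T_X)\cdot\beta,\qquad \vd=e+k+(n-3)(1-g).\]
By a theorem of V.~Alexeev and A.~Knutson \cite{AK}, the \emph{finite} maps of class $\beta$ from curves in $\fV_{g,k}$ to $X$ form a proper Deligne--Mumford stack $\oM^{\red}_{g,k}(X,\beta)$. The obstruction theory $\R\pi_*f^*T_X$ relative to $\fV_{g,k}$ gives it a virtual class of dimension $\vd$.

Let $\Chow_k(X,\beta)$ parametrise effective $1$-cycles of class $\beta$ with $k$ points on their support, and let $\cyc$ send a pointed map to its pointed image cycle. We define the \emph{reduced class}
\[Z^{\red}_{g,k}=\cyc_*\vir{\oM^{\red}_{g,k}(X,\beta)}\in A_{\vd}(\Chow_k(X,\beta)).\]
Pairing it with cohomology classes of $X$ at the $k$ points gives the \emph{reduced invariants}. In genus one they are the Vakil--Zinger invariants \cite{VZ} when $X$ is a complete intersection (Proposition~\ref{prop:VZ}), and Zinger's reduced invariants when $X$ is any threefold (see below).

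\subsection{Invariants from singular curves}
A \emph{ghost locus} $G$ on a family of curves $C\to B$ assigns to each geometric fibre a union of components $G_s\subsetneq C_s$. We require that, locally on $B$, some relative effective Cartier divisor in the smooth locus meets exactly the components outside $G$. Write $M_B(C)$, or $M_B(C;X,\beta)$, for the stack of pairs $(s,f\colon C_s\to X)$ of class $\beta$ such that $f$ contracts exactly the components of $G_s$.

\begin{dfn}
A \emph{model} of type $(g,k)$ is an integral algebraic stack $\fB$, with a family $C\to\fB$ of $k$-pointed curves of genus $g$ and a ghost locus, such that:
\begin{enumerate}
\item the family identifies a dense open substack of $\fB$ with an open substack of $\mathcal M_{g,k}$;
\item $M_\fB(C;\PP^r,d)$ is a proper Deligne--Mumford stack for all $r,d\geq1$.
\end{enumerate}
It is \emph{modular} if it is an open substack of the stack of smoothable curves with a ghost locus. We set $Z^\fB=\cyc_*\vir{M_\fB(C)}$.
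\end{dfn}

Kontsevich's stable maps, Viscardi's $m$-stable maps \cite{Vis} and finite maps all come from modular models. In the first case we write $Z^{\GW}_{g,k}$ for $Z^\fB$.

A \emph{ghost} of $C_s$ is a connected component of $G_s$. Let $\phi\colon C_s\to C_s^c$ contract each ghost to a point, with $\OO_{C_s^c}=\phi_*\OO_{C_s}$. The \emph{genus} of the ghost over $x\in C_s^c$ is $h_x=\dim(\R^1\phi_*\OO_{C_s})_x$. Let $b_x$, $\mu_x$ and $\delta_x$ be the number of branches, the multiplicity and the $\delta$-invariant at $x$, and let $k_x$ be the number of markings at $x$. The \emph{excess} of the ghost is
\[\varepsilon_x=(n-3)(h_x+\delta_x)-n(\mu_x-1)+b_x-k_x.\]
If the ghost is attached to the rest of the curve by nodes, then $\mu_x=b_x=\delta_x+1$, so
\begin{equation}\label{eq:nodal}
\varepsilon_x=(n-3)h_x+3-2b_x-k_x.
\end{equation}
A \emph{ghost tail} is a ghost of positive genus, with at most one marking, whose image $x$ is a smooth point. For $n=3$, a ghost of positive genus has negative excess if and only if it is not a ghost tail.

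\begin{mainthm}
Let $\fB$ be a model of type $(g,k)$.
\begin{enumerate}
\item If every ghost of positive genus in $\fB$ has negative excess in dimension $n$, then
\[Z^\fB=Z^{\red}_{g,k}\]
for every smooth projective $X$ of dimension $n$ and every $\beta\neq0$. In particular this holds for all threefolds if $\fB$ has no ghost tails.
\item Without any assumption on the ghosts, there are polynomials $a_1,\dots,a_g$ with rational coefficients, depending only on $\fB$, such that for every smooth projective threefold and every $\beta\neq 0$
\[Z^\fB=Z^{\red}_{g,k}+\sum_{h=1}^g a_h(e)\,Z^{\red}_{g-h,k}.\]
\item For stable maps to a threefold, these identities read
\begin{equation}\label{eq:GV}
\sum_{g\geq0}Z^{\GW}_{g,k}\,u^{2g}=\sum_{g\geq0}Z^{\red}_{g,k}\,u^{2g}\left(\frac{\sin(u/2)}{u/2}\right)^{2g-2+e}.
\end{equation}
\end{enumerate}
\end{mainthm}

The coefficient $a_h(e)$ is the contribution of one smooth unobstructed curve of genus $g-h$, see Lemma~\ref{lem:test}. In genus one, \eqref{eq:GV} says $Z^{\GW}_{1,k}=Z^{\red}_{1,k}+\frac{2-e}{24}Z^{\GW}_{0,k}$. Zinger's reduced invariants satisfy the same relation \cite[Theorem~1B]{Zin}, \cite{Sie}, so on threefolds they agree with ours. If $e>0$, or if $\beta$ is a primitive class on a Calabi--Yau threefold, \eqref{eq:GV} is the relation defining the Gopakumar--Vafa invariants. These are therefore virtual counts of finite maps.

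\subsection{Cuspidal invariants}
Let $\fM_{1,k}(m)$ be Viscardi's model. The case $m=1$ gives the cuspidal maps of \cite{BCM}. If $\fB$ is a model of type $(g,0)$, the $k$-th fibre power $\fB^{[k]}$ of its universal curve is a model of type $(g,k)$. It allows insertions without changing the stability condition.

\begin{cor}\label{cor:allgenera}
For each $g\geq1$ there is a modular model $\fT_g$ of type $(g,0)$, constructed in \S\ref{sec:tailless}, with $\fT_1=\fM_{1,0}(1)$ and
\[Z^{\fT_g^{[k]}}=Z^{\red}_{g,k}\]
for all $k$, all smooth projective threefolds and all $\beta\neq0$.
\end{cor}

The main theorem of \cite{BCM} is the case of the quintic with $g=1$ and $k=0$. When the markings take part in the stability condition, a correction appears.

\begin{cor}\label{cor:genusone}
\leavevmode
\begin{enumerate}
\item For every threefold, $Z^{\fM_{1,k}(1)}=Z^{\red}_{1,k}+\frac{k}{24}Z^{\GW}_{0,k}$.
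\item $Z^{\fM_{1,k}(m)}=Z^{\red}_{1,k}$ if $m\geq n-1$, or if $k=0$ and $m\geq\lfloor n/2\rfloor$.
\item For $\PP^4$ in degree $2$, $Z^{\fM_{1,0}(1)}\neq Z^{\red}_{1,0}$. Hence ``negative'' cannot be replaced by ``non-positive'' in the Main Theorem.
\end{enumerate}
\end{cor}

Thus Conjecture~1 of \cite{BCM} (in its 2018 arXiv version) holds without insertions, and with insertions imposed on the universal curve. It fails for Viscardi's pointed spaces: the cuspidal invariant of $\PP^3$ in degree one with two point insertions is $1/12$, and the reduced one is $0$.

\subsection{The proof of the Main Theorem}
After a proper birational base change $S\to\fB$, the ghosts can be contracted in the family by a morphism $\phi\colon C\to\oC$. Maps from $\oC$ are finite and compute $Z^{\red}_{g,k}$. The difference between the two theories is governed by the torsion sheaf $\R^1\phi_*\OO_C$. We remove this sheaf in $g$ steps, through a chain of derived algebras between $\OO_{\oC}$ and $\R\phi_*\OO_C$. Each step changes the virtual class by a residual term, and we obtain
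\[\vir{M_S(C)}=\vir{M_S(\oC)}+\sum_{h=1}^gc_{nh-1}\big(F_h-\OO(D_h)\big)\cap\vir{M_{D_h}(C_h)}.\]
Here $D_h\subset S$ is a divisor, $C_h$ is a family of genus $g-h$ with no ghosts, and $F_h$ is a vector bundle. A dimension count kills the terms coming from ghosts of negative excess. On a threefold the surviving terms are universal multiples of reduced classes.

\subsection{Relation to other works}
The proof in \cite{BCM} adapts the work of H.-L.~Chang and J.~Li \cite{CL} on maps with fields. S.~Lee and J.~Oh \cite{LO} proved Zinger's comparison formula algebraically for complete intersections; see also \cite{CM}. Gorenstein singularities give modular desingularisations of the main component in genus one \cite{RSPW} and in genus two \cite{BC}.

The closest results to \eqref{eq:GV} are D.~Nesterov's comparison of unramified and Gopakumar--Vafa invariants \cite{Nes}, and the count of bare curves by T.~Ekholm and V.~Shende \cite{ES}. These remove ghosts by expanding the target and by perturbing the Cauchy--Riemann equation, respectively. The coefficients in \eqref{eq:GV} were computed by R.~Pandharipande \cite{Pan}. Other reduced invariants in higher genus are defined in \cite{CMMP} and \cite{Xu}; we do not compare them with ours.

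We borrow several tools. The diagonalisation in Lemma~\ref{lem:contraction} is due to Y.~Hu and J.~Li \cite{HL2}, see also \cite{CMMP}. The construction in \S\ref{sec:residual} is a derived Weil restriction along a divisor, as in \cite{HKR}, and Proposition~\ref{prop:residual} is a virtual form of the residual intersection formula \cite[Chapter~9]{Ful}. The operation on algebras in \S\ref{sec:splitting} is a case of the d\'ecalage of \cite[\S8]{BO}. The models $\fT_g$ rely on D.~I.~Smyth's extremal assignments \cite{Sm2}.

\subsection{Outline of the paper}
In \S\ref{sec:models} we construct the contraction. In \S\ref{sec:residual} we prove the residual formula, and in \S\ref{sec:splitting} we use it to split the virtual class. In \S\ref{sec:cuspidal} we discuss genus one and construct $\fT_g$. The Main Theorem and its corollaries are proved in \S\ref{sec:proof}.

\subsection{Notations and conventions}
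\begin{itemize}
\item We work over $\CC$. Stacks are locally of finite type, and Chow groups have rational coefficients.
\item Gradings are cohomological. A morphism of derived stacks is \emph{quasi-smooth} if its cotangent complex is perfect of amplitude $\geq-1$. Stacks of maps carry their derived structure, and their base changes are derived.
\item From now on $X$ is smooth and only quasi-projective, as we need in Lemma~\ref{lem:test}. Cycles have proper support, and our stacks of maps are proper over $\Chow_k(X,\beta)$.
\item The morphism $\cyc$ is defined after seminormalisation \cite[I.3]{Kol}, which does not affect Chow groups. We omit push-forwards along closed immersions.
\end{itemize}

\section{Models, virtual classes and contractions}\label{sec:models}

\subsection{Ghost loci and virtual classes}
A component of a fibre belongs to a ghost locus if and only if all components of any given specialisation of it do. Two ghost loci which agree at a point agree near it, and every proper union of components of a fibre extends \'etale locally to a ghost locus. So curves with a ghost locus form an algebraic stack $\fV^{\mathrm{gh}}_{g,k}$, \'etale over $\fV_{g,k}$. Kontsevich's and Viscardi's stability conditions depend only on the pointed curve and its contracted components, and they define open substacks of $\fV^{\mathrm{gh}}_{g,k}$. For the properness of Viscardi's spaces see \cite{Vis} and \cite[\S2.2]{BCM}.

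The stack $M_B(C)$ is quasi-smooth over $B$, with relative tangent complex $\R\pi_*f^*T_X$. We use the following standard facts about virtual classes of Deligne--Mumford stacks \cite{BF,Man,Kh}.
\begin{itemize}
\item[(V1)] A quasi-smooth morphism $v\colon M'\to M$ has a bivariant virtual pull-back $v^!$. If $M$ is quasi-smooth, then $\vir{M'}=v^!\vir M$. If $M'$ is the derived zero locus of a section of a vector bundle $F$, its class pushes forward to $\ctop(F)\cap\vir M$.
\item[(V2)] For $B$ of pure dimension, $\vir{M_B(C)}$ is the virtual pull-back of $[B]$. It is the sum over the components of $B$, with multiplicities, of the corresponding classes. If $B$ is a local complete intersection, it is the virtual class of the quasi-smooth stack $M_B(C)$.
\item[(V3)] If $B'\to B$ is a \emph{modification}, that is, a proper birational morphism of Deligne--Mumford type between integral stacks, then $\vir{M_{B'}(C)}$ pushes forward to $\vir{M_B(C)}$ \cite{Cos,HW}.
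\end{itemize}

\subsection{The contraction}
The main theorem of \cite{AK} implies that finite maps of given degree from curves in $\fU_{g,k}$ to $\PP^r$ form a proper Deligne--Mumford stack. We use it in the following form.

\begin{lem}\label{lem:extension}
Let $B$ be an integral stack, $U\subset B$ a dense open substack, and $Y\to B$ a locally projective morphism. Let $\Gamma\to U$ be a family of pointed curves with a finite morphism to $Y_U$ which is birational onto its image on each fibre. After a modification $B'\to B$ with $B'$ smooth, $\Gamma$ extends to a family of pointed curves over $B'$ with a finite morphism to $Y_{B'}$.
\end{lem}

\begin{proof}
Consider the stack of finite maps from pointed curves to the fibres of $Y$. Locally on $B$ it is closed in the product of $B$ with the stack of finite maps to $\PP^r$. So it is locally a disjoint union of proper Deligne--Mumford stacks over $B$. The given maps have no automorphisms, so they embed $U$ in it. Take the closure of $U$ and apply functorial resolution of singularities.
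\end{proof}

\begin{lem}\label{lem:contraction}
Let $\fB$ be a model with ghost locus $G$, and let $G'\subset G$ be another ghost locus. There are a modification $S\to\fB$ with $S$ smooth, a family of curves $\bar\pi\colon\oC\to S$, and an $S$-morphism $\phi\colon C\to\oC$ with the following properties.
\begin{enumerate}
\item $\phi$ contracts the connected components of each $G'_s$ to distinct points and is an isomorphism elsewhere. Moreover $\phi_*\OO_C=\OO_{\oC}$.
\item Let $\cR=\R^1\phi_*\OO_C$. There are effective Cartier divisors $D_1,\dots,D_g$ on $S$, possibly empty, with local equations $t_1,\dots,t_g$, such that locally
\[\bar\pi_*\cR\cong\bigoplus_{i=1}^g\OO_S/(t_it_{i+1}\cdots t_g).\]
\item For $x\in\oC_s$, the colength of $\OO_{\oC_s,x}$ in $(\phi_{s*}\OO_{C_s})_x$ equals $\dim(\R^1\phi_{s*}\OO_{C_s})_x$.
\end{enumerate}
\end{lem}

\begin{proof}
Work first over an affine chart, with a relative divisor $H$ meeting exactly the components outside $G'$. Since $H$ is affine, the maps $H^1(\OO_C((m-1)H))\to H^1(\OO_C(mH))$ are surjective. These are Noetherian modules, so the maps are bijective for $m\gg0$. Then $H^0(\OO_C(mH))\to H^0(\OO_H(mH))$ is onto, and $\OO_C(mH)$ is globally generated. Stein factorisation gives a morphism $C\to Y$ which contracts exactly $G'$. It is determined by its fibres and commutes with flat base change. Hence it descends to $\fB$.

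Over the locus of smooth curves we have $Y=C$. Lemma~\ref{lem:extension} extends this family to $\oC\to S$, finite over $Y_S$. Both $C$ and $\oC$ are flat over the smooth stack $S$, with reduced fibres and smooth generic fibre, so both are normal. Thus $\oC$ is the normalisation of the main component of $Y_S$, and $C\to Y_S$ factors through it. Zariski's Main Theorem gives (1).

The support of $\cR$ is finite over $S$, and its formation commutes with base change. The sheaf $\bar\pi_*\cR$ is torsion. Its fibres are quotients of $H^1(\OO_{C_s})$, so it is locally generated by $g$ elements. Blow up its Fitting ideals and resolve singularities; (1) persists by normality. Now all ideals of minors of a local presentation matrix are principal. One entry then divides all the others, and row and column operations with induction put the matrix in Smith normal form. This proves (2). The divisors $D_i$ are global because the Fitting ideals determine them.

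Restricting the triangle $\OO_{\oC}\to\R\phi_*\OO_C\to\cR[-1]$ to a fibre gives
\[\phi_{s*}\OO_{C_s}/\OO_{\oC_s}=\Tor_1^S(\cR,\CC(s)),\qquad \R^1\phi_{s*}\OO_{C_s}=\cR\otimes\CC(s).\]
\'Etale locally at $s$, the module $\bar\pi_*\cR$ is a direct sum over the points $x$. Each summand is torsion of projective dimension at most one, so its $\Tor_0$ and $\Tor_1$ have the same dimension. This proves (3).
\end{proof}

We give $\oC$ the images of the markings, and the ghost locus formed by the images of the components of $G$ outside $G'$. If $G'=G$, then $M_S(\oC)$ parametrises finite maps.

\section{A residual formula for virtual classes}\label{sec:residual}

Let $S$ be an algebraic stack and $D\subset S$ an effective Cartier divisor. For $T\to S$ write $T_D=T\times_SD$. Suppose we are given:
\begin{itemize}
\item derived Deligne--Mumford stacks $M$ and $N$ of finite type, quasi-smooth over $S$ and over $D$ respectively;
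\item a $D$-morphism $\iota\colon N\to M_D$ which is an isomorphism on classical truncations, and whose tangent complex is $F[-2]$ for a vector bundle $F$ of rank $r\geq1$.
\end{itemize}
Define a functor on derived $S$-schemes by
\begin{equation}\label{eq:dilatation}
M'(T)=M(T)\times_{M_D(T_D)}N(T_D).
\end{equation}
We call it the \emph{dilatation} of $M$ along $(D,N)$. It commutes with any base change under which $D$ remains a Cartier divisor.

\begin{lem}\label{lem:dilatation}
$M'\to M$ is a closed immersion, and an isomorphism away from $D$. The stack $M'_D$ is the derived zero locus in $N$ of a section of $F(-D)$. In particular $M'$ is quasi-smooth over $S$.
\end{lem}

\begin{proof}
The first claim is local, so let $M$ be affine, $D=\{t=0\}$ and $F$ trivial. The cofibre of $\OO_{M_D}\to\OO_N$ lies in degrees $\leq-2$, and its $H^{-2}$ is $H^{-2}(\mathbb L_\iota)=F^\vee$ \cite[\S7.4.3]{Lur}. A basis gives a map $\CC^r[1]\to\OO_{M_D}$ with a null-homotopy in $\OO_N$. In other words, setting $\Omega=\{0\}\times_{\Aff^r}\{0\}$, it gives morphisms
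\[M_D\to\Omega,\qquad N\to M_D\times_\Omega\{0\}.\]
The second is an isomorphism on truncations and on cotangent complexes, hence an equivalence. The functor $T\mapsto\Omega(T_D)$ is the fibre of $t\colon\OO_T^r\to\OO_T^r$. It is represented by the derived zero locus $W=\{ty_1=\dots=ty_r=0\}\subset\Aff^r_S$. Therefore $M'=M\times_WS$, where $S\to W$ is the zero section. This proves the first claim.

Now let $T$ lie over $D$. Then $T_D\to T$ has a section, which makes $T_D$ the trivial square-zero extension of $T$ by $\OO_T(-D)[1]$. A $T$-point of $M'$ amounts to a point $z\in N(T)$ and an extension of $z$ to $T_D$ lifting the map $T_D\to M_D$ induced by $\iota z$. The obstruction to such an extension is a map
\[z^*\mathbb L_\iota=z^*F^\vee[2]\longrightarrow\OO_T(-D)[2],\]
natural in $z$, and the space of extensions is the space of its null-homotopies. This identifies $M'_D$ with the zero locus of a section of $F(-D)$. So $M'_D$ is quasi-smooth over $D$. The last claim follows, since amplitude can be checked at points.
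\end{proof}

\begin{prop}\label{prop:residual}
If $S$ is smooth and irreducible, then in $A_*(M)$
\[\vir M=\vir{M'}+c_{r-1}\big(F-\OO(D)\big)\cap\vir N.\]
\end{prop}

\begin{proof}
Let $\widetilde S$ be the blow-up of $S\times\PP^1$ along $D\times\{0\}$. It is a local complete intersection, and its exceptional divisor $P$ is a $\PP^1$-bundle over $D$. The fibre over $\infty$ is $S$. The fibre over $0$ is $S_0+P$, where $S_0\cong S$ and $S_0\cap P=D$. The pull-back of $D$ is $\widetilde D+P$, where $\widetilde D$ is disjoint from $S_0$ and meets $P$ in a section.

Let $\widetilde M$ be the dilatation of $M\times_S\widetilde S$ along $(P,N_P)$, where $N_P=N\times_DP$. Its restriction over $\infty$ is $M$, and its restriction to $S_0$ is $M'$. By Lemma~\ref{lem:dilatation}, its restriction to $P$ is the zero locus in $N_P$ of a section of $F(-P)$. Intersect $\vir{\widetilde M}$ with the two fibres and push forward along the proper morphism $\widetilde M\to M$. By (V1),
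\[\vir M=\vir{M'}+p_*\big(\ctop(F(-P))\cap p^*\vir N\big),\]
where $p\colon N_P\to N$ is the projection.

Write $D$ also for $c_1(\OO(D))$. Put $\xi=c_1(\OO(\widetilde D))$ and $\Phi(y)=\sum_ic_i(F)y^{r-i}$. Then
\[\ctop(F(-P))=\Phi(\xi-D)=\Phi(-D)+\xi\,\Psi(\xi)\]
for a polynomial $\Psi$. The first summand pushes forward to zero. Multiplication by $\xi$ restricts to the section $\widetilde D\cap P$. There $\OO(P)\cong\OO(-S_0)$ is trivial, so $\xi=D$. The push-forward is therefore $\Psi(D)\cap\vir N$, and
\[\Psi(D)=\sum_{i=0}^{r-1}c_i(F)(-D)^{r-1-i}=c_{r-1}\big(F-\OO(D)\big).\qedhere\]
\end{proof}

\section{Splitting the virtual class}\label{sec:splitting}

We keep the notation of Lemma~\ref{lem:contraction}.

\begin{thm}\label{thm:splitting}
For $1\leq h\leq g$ there are a family $\pi\colon C_h\to D_h$ of curves of genus $g-h$, finite over $\oC$, and a coherent sheaf $\cR_h$ on $C_h$, finite and flat of rank $h$ over $D_h$. They are independent of $X$, and on each fibre
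\begin{equation}\label{eq:between}
\OO_{\oC_s}\subset\OO_{C_{h,s}}\subset\phi_{s*}\OO_{C_s}.
\end{equation}
The stacks $M_S(\oC)$ and $M_{D_h}(C_h)$ are closed in $M_S(C)$. With $F_h=\pi_*(\cR_h\otimes f^*T_X)$, we have
\begin{equation}\label{eq:splitting}
\vir{M_S(C)}=\vir{M_S(\oC)}+\sum_{h=1}^gc_{nh-1}\big(F_h-\OO(D_h)\big)\cap\vir{M_{D_h}(C_h)}.
\end{equation}
\end{thm}

Since $\phi$ has connected fibres, \eqref{eq:between} shows that $C_{h,s}\to\oC_s$ is a birational homeomorphism. The markings and the ghost locus of $C_h$ are induced from $C$, as for $\oC$.

\begin{proof}
\emph{Step I: a chain of algebras.} We construct commutative algebras in the derived $\infty$-category of quasi-coherent sheaves on $\oC$,
\[\OO_{\oC}=\cA_0\to\cA_1\to\dots\to\cA_g=\R\phi_*\OO_C,\]
whose only cohomology sheaves are
\[H^0(\cA_h)=\OO_{\oC},\qquad H^1(\cA_h)=t_{h+1}\cdots t_g\,\cR\subset\cR.\]
Suppose $\cA_h$ is given, and put $D=D_h$. Locally $\bar\pi_*H^1(\cA_h)\cong\bigoplus_{i\leq h}\OO_S/(t_i\cdots t_h)$. Hence
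\[\cR_h:=H^1(\cA_h)\otimes\OO_D\quad\text{and}\quad \Tor_1^S(H^1(\cA_h),\OO_D)\]
are both finite and flat of rank $h$ over $D$. The derived restriction $\cA_{h,D}$ has cohomology in degrees $0$ and $1$. Its $H^1$ is $\cR_h$, and there is an exact sequence
\[0\to\OO_{\oC_D}\to H^0(\cA_{h,D})\to\Tor_1^S(H^1(\cA_h),\OO_D)\to0.\]
Define $C_h=\Spec_{\oC_D}H^0(\cA_{h,D})$. It is flat over $D$ with fibres of genus $g-h$, and $\cR_h$ is an $\OO_{C_h}$-module. Since both cohomology sheaves are flat, their formation commutes with base change to classical $D$-schemes.

The cone of $\cA_h\to\cA_g$ is $(\cR/t_{h+1}\cdots t_g\cR)[-1]$. Its derived fibres lie in degrees $0$ and $1$. So $H^0(\cA_{h,s})\to H^0(\cA_{g,s})=\phi_{s*}\OO_{C_s}$ is injective. This proves \eqref{eq:between}, and shows that the fibres of $C_h$ are reduced and connected.

The truncation $\OO_{C_h}=\tau^{\leq0}\cA_{h,D}\to\cA_{h,D}$ is a morphism of algebras. Set
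\begin{equation}\label{eq:pullback}
\cA_{h-1}=\cA_h\times_{\cA_{h,D}}\OO_{C_h}.
\end{equation}
As a complex this is the fibre of $\cA_h\to\cR_h[-1]$, so it has the required cohomology. Finally $H^1(\cA_0)=0$, so $\cA_0=\OO_{\oC}$.

\smallskip
\emph{Step II: a chain of moduli spaces.} Let $T$ be a derived affine $S$-scheme. Working \'etale locally, we assume that the curves over $T$ are schemes. A point $f\colon C_T\to X$ of $M_S(C)$ is constant on the fibres of $\phi_T$. It therefore induces a continuous map $\bar f\colon|\oC_T|\to|X|$ and a morphism of sheaves of algebras
\[\bar f^{-1}\OO_X\to\R\phi_{T*}\OO_{C_T}=\cA_{g,T}.\]
Let $M_h(T)$ be the space of such $f$ together with a lift of this morphism to $\cA_{h,T}$. For $T$ over $D_h$, define $N_h(T)$ in the same way, using lifts to $\OO_{C_{h,T}}$. A lift to the structure sheaf of a curve is a factorisation of $f$ through that curve. Hence
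\[M_g=M_S(C),\qquad M_0=M_S(\oC),\qquad N_h=M_{D_h}(C_h).\]

Assume by descending induction that $M_h$ is closed in $M_g$ and quasi-smooth over $S$. Consider the natural morphism $\iota\colon N_h\to(M_h)_{D_h}$. For classical $T$ over $D_h$ we have $\OO_{C_{h,T}}=\tau^{\leq0}\cA_{h,T}$. Every map from $\bar f^{-1}\OO_X$ factors uniquely through this truncation, so $\iota$ is an isomorphism on classical truncations.

Deformations of a morphism of algebras $\bar f^{-1}\OO_X\to\cA$ are derivations, and are governed by $\R\Gamma(\bar f^{-1}T_X\otimes\cA)$. The fibre of $\OO_{C_h}\to\cA_{h,D_h}$ is $\cR_h[-2]$. So the tangent complex of $\iota$ is $F_h[-2]$, where $F_h$ is locally free of rank $nh$. We are in the setting of \S\ref{sec:residual}.

The fibre product \eqref{eq:pullback} commutes with derived base change. A lift to $\cA_{h-1,T}$ is thus a lift to $\cA_{h,T}$ together with a further lift to $\OO_{C_h}$ over $T_{D_h}$. Comparing with \eqref{eq:dilatation}, we see that $M_{h-1}$ is the dilatation of $M_h$ along $(D_h,N_h)$. Lemma~\ref{lem:dilatation} completes the induction. Summing the identities of Proposition~\ref{prop:residual} over $h$ gives \eqref{eq:splitting}.
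\end{proof}

\begin{cor}\label{cor:proper}
Suppose $G'=G$. The morphism $D_h\to\fU_{g-h,k}$ defined by $C_h$ is proper and of Deligne--Mumford type. The morphism $S\to\fV_{g,k}$ defined by $\oC$ is a modification.
\end{cor}

\begin{proof}
The base change of the first morphism to the stack of finite maps of degree $d$ to $\PP^r$ has source $M_{D_h}(C_h;\PP^r,d)$. This is closed in $M_S(C;\PP^r,d)$, which is proper and Deligne--Mumford because $\fB$ is a model. So the base change is a morphism between proper Deligne--Mumford stacks. As $r$ and $d$ vary, the open substacks where $H^1(f^*\OO(1))=0$ form a smooth cover of $\fU_{g-h,k}$, and the claim follows by descent. The same argument applies to the second morphism, which is birational by the definition of a model.
\end{proof}

\section{Cuspidal maps and their analogue in higher genus}\label{sec:cuspidal}

\subsection{Reduced invariants in genus one}
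Let $\widetilde{\mathcal M}$ be the Vakil--Zinger desingularisation of the main component of $\oM_{1,k}(\PP^r,d)$. For $l\geq1$ it carries a vector bundle $\mathcal V_l=\tilde\pi_*\tilde f^*\OO(l)$, whose fibres inject into $H^0(C,f^*\OO(l))$ \cite{VZ,HL1}.

\begin{prop}\label{prop:VZ}
Let $X\subset\PP^r$ be a smooth complete intersection of degrees $l_1,\dots,l_c$. Then in $A_*(\Chow_k(\PP^r,d))$
\[\sum_{\deg\beta=d}Z^{\red}_{1,k}(X,\beta)=\cyc_*\Big(\prod_i\ctop(\mathcal V_{l_i})\cap[\widetilde{\mathcal M}]\Big).\]
\end{prop}

\begin{proof}
Let $L$ be an ample, globally generated line bundle on a curve of genus one. We claim that $H^1(L)=0$. Otherwise there is a non-zero $\theta\in H^0(\omega\otimes L^{-1})$. Since $\omega$ is torsion-free, $\theta$ is generically non-zero on some component. The sections of $L$ span a space of dimension at least two on that component. So $\theta\cdot H^0(L)\subset H^0(\omega)$ has dimension at least two, which is impossible.

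Apply Lemma~\ref{lem:contraction} to Kontsevich's model with $G'=G$. By the claim, $N=M_S(\oC;\PP^r,d)$ is smooth over $S$. Maps from smooth curves are thus dense in $N$, and $N$ is a modification of the main component. The sheaves $\bar\pi_*f^*\OO(l_i)$ are vector bundles on $N$, and the maps to $X$ form the derived zero locus of a section of their sum. By (V1), (V3) and Corollary~\ref{cor:proper}, their top Chern classes compute the left-hand side.

Pass to a common modification of $N$ and $\widetilde{\mathcal M}$. There the pull-backs of $\bar\pi_*f^*\OO(l)$ and $\mathcal V_l$ both inject fibrewise into $H^0(C,f^*\OO(l))$. Locally they are therefore subbundles of the vector bundle $\pi_*(f^*\OO(l)(A))$, for a sufficiently ample relative divisor $A$. They agree generically, so they are equal.
\end{proof}

\subsection{A local computation}
Smyth's space $\oM_{1,2}(1)$ of $1$-stable curves is $\PP(2,3,4)$, with Hodge bundle $\mathbb E=\OO(1)$, and all its curves have trivial dualising sheaf \cite{Sm1,LP}. In particular $\int c_1(\mathbb E)^2=1/24$.

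\begin{lem}\label{lem:local}
Consider the $1$-stable maps whose only ghost is a curve $Y\in\oM_{1,2}(1)$, in one of the following situations.
\begin{enumerate}
\item $n=3$. One point of $Y$ is a marking. The other is attached to a smooth embedded rational curve with $H^1(f^*T_X)=0$.
\item $X=\PP^4$ and $k=0$. The two points of $Y$ are attached to distinct lines.
\end{enumerate}
These maps form a smooth open substack of dimension $\vd+2$. It is a bundle with fibre $\oM_{1,2}(1)$, and the virtual class has degree $1/24$ on the fibres.
\end{lem}

\begin{proof}
The locus is such a bundle over a smooth base of dimension $\vd$. Let $x=f(Y)$, and let $Q$ be the quotient of $T_xX$ by the tangent lines of the attached curves. In both cases $\dim Q=2$.

The normalisation sequence gives $H^1(C,f^*T_X)=H^1(\OO_Y)\otimes T_xX$. The obstruction space is its quotient by the image of the deformations of the pointed curve. Let $zw=0$ be an attaching node, with $w$ a coordinate on $Y$. The smoothing of this node maps to the class of the principal part $w^{-1}\,df(\partial_z)$. The class of $w^{-1}$ in $H^1(\OO_Y)$ is non-zero, because $\omega_Y$ is trivial. So the obstruction space is a quotient of $H^1(\OO_Y)\otimes Q$, and the tangent space has dimension at most $\vd+2$.

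Equality must hold. Hence the locus is open and smooth, with obstruction bundle $\mathbb E^\vee\otimes Q$. On a fibre this is $(\mathbb E^\vee)^{\oplus2}$.
\end{proof}

\subsection{The models $\fT_g$}\label{sec:tailless}
Let $\fM$ be Kontsevich's model of type $(g,0)$, with $g\geq1$. A \emph{rational tail} is a connected subcurve of genus zero meeting its complement in one point. By stability it is never contained in $G$. Call it \emph{light} if its complement is not contained in $G$ either. A ghost component is \emph{kept} if a light rational tail is attached to it. Let $G'$ be the union of the other ghost components. For $g=1$, these are exactly the ghost elliptic tails.

\begin{lem}\label{lem:rule}
Let a component $Y$ specialise to a subcurve $Y_0$. Then $Y$ belongs to $G'$ if and only if all components of $Y_0$ do. In particular $G'$ is a ghost locus.
\end{lem}

\begin{proof}
This holds for $G$, so assume that $Y$ and $Y_0$ lie in $G$. A light tail attached to $Y$ specialises to a light tail attached to a component of $Y_0$.

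Conversely, let a light tail $R$ be attached to a component of $Y_0$. If its node persists in the generic fibre, it is the limit of a light tail attached to $Y$. Otherwise $Y_0$ contains the first component of $R$. It does not contain all of $R$, so moving outwards we leave $Y_0$ through a node which persists. This node cuts off a smaller rational tail, which is again light, and we are in the previous case.

To obtain the divisor required of a ghost locus, choose a local section through each component outside $G'$.
\end{proof}

Apply Lemma~\ref{lem:contraction} to $G'$, and let $\fT_g$ be the image of the morphism $S\to\fV^{\mathrm{gh}}_{g,0}$ defined by $\oC$.

\begin{prop}\label{prop:tailless}
$\fT_g$ is a modular model, and all its ghosts have $b_x\geq2$. Moreover $\fT_1=\fM_{1,0}(1)$.
\end{prop}

\begin{proof}
For $N\geq1$, declaring the unmarked components to be ghosts gives a smooth morphism $\oM_{g,N}\to\fM$. By Lemma~\ref{lem:rule}, $G'$ defines an extremal assignment $\mathcal Z$ on $\oM_{g,N}$. Consider the smoothable curves obtained from stable ones by contracting each connected component of $\mathcal Z$ to a singularity of the same genus, with one branch for each attaching node. By \cite[Theorem~1.9]{Sm2} they form a proper open substack $\oM_{g,N}(\mathcal Z)\subset\fV_{g,N}$, and they have finite automorphism groups. By Lemma~\ref{lem:contraction}(3), $\oC$ defines a morphism
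\begin{equation}\label{eq:smyth}
S\times_\fM\oM_{g,N}\to\oM_{g,N}(\mathcal Z).
\end{equation}
It is proper and dominant, hence surjective.

Let $P_N\subset\fV_{g,N}$ be the open locus where the markings are smooth and distinct, and each component carries either none or at least three. The $P_N$ form a smooth cover of $\fV^{\mathrm{gh}}_{g,0}$. Since $\phi$ sends $G'$ to singular points, the base change of $S\to\fV^{\mathrm{gh}}_{g,0}$ to $P_N$ is the restriction of \eqref{eq:smyth}. So $\fT_g$ is open, and $S\to\fT_g$ is proper and surjective.

By Theorem~\ref{thm:splitting}, $M_S(\oC;\PP^r,d)$ is proper. It maps properly onto the stack of maps from curves in $\fT_g$, which is therefore also proper. An automorphism of such a map permutes the preimage of a general cubic, and marking these points gives a curve in $\oM_{g,3d}(\mathcal Z)$. So the automorphism groups are finite, and $\fT_g$ is a model.

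Every ghost of $\oC_s$ is the image of a ghost of $C_s$ containing a kept component. The latter ghost meets non-ghost components both inside and outside the corresponding light tail. Hence $b_x\geq2$. For $g=1$ the contraction replaces a ghost elliptic tail by a unibranch singularity of genus one, that is, by a cusp. The resulting curves are exactly those of $\fM_{1,0}(1)$.
\end{proof}

\section{Contribution of the ghosts and proof of the Main Theorem}\label{sec:proof}

Let $\fB$ be a model and take $G'=G$. Let $E$ be an irreducible component of $D_h$, with its reduced structure and with multiplicity $m_E$. Set
\[\gamma_h=c_{nh-1}\big(F_h-\OO(D_h)\big),\qquad Z_{h,E}=\cyc_*\big(\gamma_h\cap\vir{M_E(C_h)}\big).\]
Theorem~\ref{thm:splitting} and Corollary~\ref{cor:proper}, together with (V2) and (V3), give
\begin{equation}\label{eq:sum}
Z^\fB=Z^{\red}_{g,k}+\sum_{h=1}^g\sum_{E\subset D_h}m_E\,Z_{h,E}.
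\end{equation}
For given $X$ and $\beta$, only finitely many of the stacks $M_E(C_h)$ are non-empty.

\subsection{The terms which push forward to zero}

\begin{lem}\label{lem:vanishing}
Let $U\subset E$ be dense and open, and let $\Gamma\to U$ be a family of pointed curves with a finite morphism to $C_h$, birational on each fibre. Let $\Sigma\subset\Gamma$ be closed and finite over $U$, and assume that the singularities of the fibres outside $\Sigma$ are smoothable. For general $s\in U$ put
\[w=e+k+(n-3)\chi(\OO_{\Gamma_s})+\sum_{x\in\Sigma_s}\big((n-3)\delta_x-n(\mu_x-1)+b_x-k_x\big),\]
with the invariants computed on $\Gamma_s$. If $w<\vd$, then $Z_{h,E}=0$.
\end{lem}

\begin{proof}
Let $\Gamma^\nu_s$ be the normalisation of $\Gamma_s$ at $\Sigma_s$; it may be disconnected. Its singularities are smoothable, so it is smoothable, see \cite[\S1.2]{Sm2}. Let $\Gamma'_s$ be the intermediate curve whose local ring at $x\in\Sigma_s$ is $\CC+\mathfrak m_x\OO_{\Gamma^\nu_s}$. The ideal $\mathfrak m_x\OO_{\Gamma^\nu_s}$ has colength $\mu_x$, so
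\[\chi(\OO_{\Gamma^\nu_s})=\chi(\OO_{\Gamma_s})+\sum\delta_x,\qquad\chi(\OO_{\Gamma'_s})=\chi(\OO_{\Gamma^\nu_s})-\sum(\mu_x-1).\]
After shrinking $U$, the curves $\Gamma'_s$ form a family. Let $\fY$ be a resolution of the closure of its image in the stack of pointed curves.

Up to discrete data, $\Gamma'_s$ is determined by $\Gamma^\nu_s$, the $\sum b_x$ points over $\Sigma_s$, and the remaining $k-\sum k_x$ markings. Automorphisms of these data act faithfully on $\Gamma'_s$. Hence
\[\dim\fY\leq-3\chi(\OO_{\Gamma^\nu_s})+k+\sum(b_x-k_x).\]
The stack $M_\fY(\Gamma')$ of finite maps is Deligne--Mumford and quasi-smooth. Its virtual dimension is $\dim\fY+e+n\chi(\OO_{\Gamma'_s})\leq w$.

By Lemma~\ref{lem:extension}, over a smooth modification $E'$ of $E$ the family $\Gamma'$ extends, with a finite morphism $\nu\colon\Gamma'\to C_h$. After a further modification, $E'$ maps to $\fY$. By specialisation, $\nu_*[\Gamma'_s]=[C_{h,s}]$ for every $s\in E'$, so $\nu$ is birational on every fibre. Thus $\OO_{C_h}\to\nu_*\OO_{\Gamma'}$ is fibrewise injective, and its cokernel $\mathcal K$ is finite and flat over $E'$. Consider
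\[v\colon M_{E'}(C_h)\longrightarrow M_{E'}(\Gamma')\longrightarrow M_\fY(\Gamma').\]
The first arrow is composition with $\nu$, and has tangent complex $\pi_*(\mathcal K\otimes f^*T_X)[-1]$. The second is a base change of a morphism between smooth stacks. So $v$ is quasi-smooth, and it commutes with $\cyc$.

Represent $\vir{M_\fY(\Gamma')}$ by a cycle with support $W$, of dimension at most $w$. By (V1), $\gamma_h\cap\vir{M_{E'}(C_h)}$ is supported on $v^{-1}(W)$. By (V3), $Z_{h,E}$ is then a class of dimension $\vd$ supported on $\cyc(W)$. It vanishes because $w<\vd$.
\end{proof}

\subsection{The remaining terms on a threefold}

\begin{lem}\label{lem:multiple}
Let $n=3$. There is a polynomial $I_{h,E}$, independent of $X$ and $\beta$, such that
\[Z_{h,E}=I_{h,E}(e)\,Z^{\red}_{g-h,k}.\]
It is zero for all but finitely many $E$.
\end{lem}

\begin{proof}
Suppose first that the general fibre of $C_h$ over $E$ is singular or has two equal markings. Apply Lemma~\ref{lem:vanishing} to $\Gamma=C_h$, taking for $\Sigma$ the points which are singular or carry at least two markings. Each contributes $-3(\mu_x-1)+b_x-k_x<0$, since $b_x\leq\mu_x$. So $w<e+k=\vd$, and we take $I_{h,E}=0$.

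Otherwise $C_h$ defines a morphism $E\to\fV_{g-h,k}$, sending the generic point to $\mathcal M_{g-h,k}$. Choose a resolution $\fY$ of $\fV_{g-h,k}$ and a smooth modification $E'$ of $E$ with a morphism $q\colon E'\to\fY$. By Corollary~\ref{cor:proper}, $q$ is proper and of Deligne--Mumford type. It is quasi-smooth of relative dimension $3h-1$.

For $y\in\fY(\CC)$ and a vector bundle $V$ of rank three on the corresponding curve, set
\[I(y,V)=\deg\Big(c_{3h-1}\big(\pi_*(\cR_h\otimes V)-\OO(D_h)\big)\cap q^![y]\Big).\]
Since $q$ is proper, this number is locally constant in families. The stack of pairs $(y,V)$ with $V$ of total degree $e$ is smooth over $\fY$, so the part lying over smooth curves is dense in it. That part is irreducible, because the stack of bundles of given rank and degree on a smooth curve is irreducible. Thus $I(y,V)$ depends only on $e$; call it $I_{h,E}(e)$.

To evaluate it, take a smooth curve and $V=\OO^{\oplus2}\oplus\OO(ex)$. In $K$-theory $[V]=3+e([\OO(x)]-1)$, so $I_{h,E}$ is a polynomial. It vanishes unless $q$ is dominant. By Corollary~\ref{cor:proper}, only finitely many $E$ are dominant.

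The morphism $v\colon M_{E'}(C_h)\to M_\fY$ to the stack of finite maps over $\fY$ is a base change of $q$. For an integral closed substack $W\subset M_\fY$, the class $v_*(\gamma_h\cap v^![W])$ lies in $A_{\dim W}(W)$. It is therefore a multiple of $[W]$. Restricting to a general point $(y,f)$ shows that the multiple is $I(y,f^*T_X)=I_{h,E}(e)$. Apply this to a cycle representing $\vir{M_\fY}$, and conclude by (V1) and (V3).
\end{proof}

Set $a_h=\sum_Em_EI_{h,E}$. To compute it, let $B$ be a smooth curve of genus $g-h$, and let $V$ be a bundle of rank two on $B$ with $H^1(V)=0$ and $h^0(V)=e$. Such bundles exist for all large $e$. Let $X_V$ be the total space of $V$, and let $\beta=[B]$, so that $c_1(T_{X_V})\cdot\beta=e$. The effective cycles of class $\beta$ are the sections of $V$. So $\Chow_k(X_V,\beta)$ is the irreducible variety $P=H^0(V)\times B^k$, of dimension $\vd$.

\begin{lem}\label{lem:test}
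For the target $X_V$ we have $Z^\fB=a_h(e)[P]$.
\end{lem}

\begin{proof}
A finite map of degree one from a curve to $B$ is an isomorphism. So the reduced classes of $X_V$ vanish in all genera except $g-h$. In that genus the moduli space is $P$, and it is unobstructed. Now apply \eqref{eq:sum} and Lemma~\ref{lem:multiple}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of the Main Theorem]
(1) Let $E$ be a component of $D_h$. Over a dense open subset of $E$ the curves $C_s^c$ form a family $\Gamma$, which maps to $C_h$ by \eqref{eq:between}. Let $\Sigma$ consist of the images of the ghosts of positive genus. It is non-empty, because $\cR$ has non-zero fibres over $D_h$. By Lemma~\ref{lem:contraction}(3), $C_s^c$ is isomorphic to $\oC_s$ away from $\Sigma$, so its singularities there are smoothable. Moreover $\chi(\OO_{C_s^c})=1-g+\sum h_x$. In Lemma~\ref{lem:vanishing} we therefore have
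\[w=\vd+\sum_{x\in\Sigma_s}\varepsilon_x<\vd.\]
So all the terms $Z_{h,E}$ in \eqref{eq:sum} vanish.

(2) This is \eqref{eq:sum} combined with Lemma~\ref{lem:multiple}.

(3) We use Lemma~\ref{lem:test}. The virtual class of stable maps is compatible with forgetting markings, and the maps have degree one over $B$, so we may take $k=0$. Then $\oM_g(X_V,\beta)=H^0(V)\times\oM_g(B,[B])$, and
\[a_h(e)=\int_{\vir{\oM_g(B,[B])}}\ctop(\R^1\pi_*f^*V).\]
This is the degenerate contribution of the curve $B$. By \cite[Theorem~3]{Pan}, it is the coefficient of $u^{2h}$ in $\big(\frac{\sin(u/2)}{u/2}\big)^{2(g-h)-2+e}$. This holds for all large $e$, and hence for all $e$, since both sides are polynomials.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:allgenera}]
By Proposition~\ref{prop:tailless}, $\fT_g^{[k]}$ has no ghost tails.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:genusone}]
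On an $m$-stable curve, a generator of $H^0(\omega_C)$ is non-zero on every component of the minimal genus one subcurve. So $H^1(\OO_C)$ is spanned by a principal part at a general point of any one of these components. If one of them is not a ghost, this class maps to zero under the surjection $H^1(\OO_C)\to H^0(\R^1\phi_*\OO_C)$. A ghost of positive genus therefore contains the minimal genus one subcurve. It is attached by nodes, and it has $h_x=1$, $b_x\geq1$ and $b_x+k_x>m$. By \eqref{eq:nodal} its excess is $n-2b_x-k_x$. This proves (2).

For (1), apply Lemma~\ref{lem:test} with $B=\PP^1$. Over a point of $P$ with distinct markings, a $1$-stable map has a single ghost. This ghost has genus one and carries exactly one of the $k$ markings. By Lemma~\ref{lem:local}(1), $a_1=k/24$. Finally $Z^{\red}_{0,k}=Z^{\GW}_{0,k}$ by \eqref{eq:GV}.

For (3) we have $\vd=10$. A finite birational map from a curve onto a reduced conic is an isomorphism. So finite maps of genus one and degree two are double covers of lines. Double lines form a family of dimension six, hence $Z^{\red}_{1,0}=0$. The image of every $1$-stable map lies in the ten-dimensional variety $W$ of singular conics. Over the general point of $W$ we find the maps of Lemma~\ref{lem:local}(2). So $Z^{\fM_{1,0}(1)}=\frac1{24}[W]$, which is non-zero because the Chow variety is projective. Here all ghosts of positive genus have excess $4-2b_x\leq0$.
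\end{proof}

\begin{ex}
Formula \eqref{eq:GV} can be checked directly on double covers. Let $X$ be the total space of $\OO_{\PP^1}(-1)^{\oplus2}$ and $\beta=2[\PP^1]$. The finite maps of genus $g$ are the curves $y^2=p$, where $p$ is a non-zero binary form of degree $2g+2$. They form the stack $\PP(2,\dots,2)$ of dimension $2g+2$. The obstruction bundle is a sum of $2g+2$ copies of a line bundle of weight $\pm1$, so the reduced invariant is $2^{-2g-3}$. Then
\[\sum_{g\geq0}2^{-2g-3}\big(2\sin(u/2)\big)^{2g-2}=\frac{1}{2\,(2\sin u)^2},\]
which is the degree two Gromov--Witten series computed in \cite{FP}.
\end{ex}

\end{document}
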